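\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[noadjust]{cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\ord}{ord}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\numberwithin{equation}{section}

\begin{document}

\title{On complete biconservative hypersurfaces in space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete non-$CMC$ biconservative hypersurfaces immersed in a space form of any dimension. Each of them is generated by an isoparametric submanifold of codimension two and a plane curve solving an explicit $ODE$. Every compact biconservative hypersurface in $\R^{m+1}$, in $\mathbb{H}^{m+1}$ or in an open hemisphere is $CMC$. As an application, we prove the Balmu\c{s}--Montaldo--Oniciuc conjecture for hypersurfaces: every biharmonic hypersurface of $\mathbb{S}^{m+1}$ is $CMC$.
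\end{abstract}

\maketitle

\section{Introduction}

An isometric immersion is \textit{biharmonic} if it is a critical point of the bienergy $\frac12\int|\tau(\varphi)|^2$, where $\tau(\varphi)$ is the tension field. It is \textit{biconservative} if the tangent part of the Euler--Lagrange equation holds. Let $\varphi:M^m\to N^{m+1}(c)$ be a hypersurface in a space form, with unit normal $\eta$, shape operator $A$ and mean curvature function $f=\trace A$. Then $M$ is biconservative when
\begin{equation}\label{eq:bicons}
A(\grad f)=-\frac f2\grad f,
\end{equation}
and biharmonic when, in addition,
\begin{equation}\label{eq:bih}
\Delta f+(|A|^2-mc)f=0,\qquad \Delta=-\operatorname{div}\grad
\end{equation}
(see the survey \cite{FO}). Hypersurfaces of constant mean curvature ($CMC$) satisfy \eqref{eq:bicons}, and the problem is to find the other solutions.

For surfaces the local answer was given in \cite{HV,CMOP}. S.~Nistor and C.~Oniciuc proved in \cite{NO1} that a complete embedded non-$CMC$ biconservative surface in $\R^3$ belongs to one family of homothetic surfaces of revolution, and hence is not compact. In \cite{NO2} they extended the uniqueness to immersed surfaces in $N^3(c)$. Closed surfaces were also studied in \cite{MP}.

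In higher dimensions, H.~Bibi, M.~Soret and M.~Ville \cite{BSV} obtained a local result in $\R^{m+1}$: near a regular point of $f$, the level sets of $f$ are isoparametric. Global results have been proved under symmetry assumptions, most recently by S.~Montaldo, C.~Oniciuc, A.~Ratto and A.~Siffert \cite{MORS}, or under curvature assumptions, as in \cite{K,AKY}.

Here we solve the global problem for every $m$ and every $c$, with no assumption of symmetry, curvature or embeddedness. The main result, Theorem \ref{th:main}, describes all complete non-$CMC$ biconservative hypersurfaces in terms of an isoparametric submanifold and a profile curve. In $\R^{m+1}$ this becomes an explicit list (Theorem \ref{th:euclid}), whose case $m=2$ contains the main theorem of \cite{NO1}.

The method also applies to the conjecture of A.~Balmu\c{s}, S.~Montaldo and C.~Oniciuc \cite{BMO} that biharmonic submanifolds of spheres are $CMC$. For $c\le0$, biharmonic hypersurfaces were recently shown to be minimal (see \cite{FHY,Wang} and the work of Abraham cited in \cite{FHY}). For hypersurfaces of spheres the conjecture was known in low dimensions or under extra hypotheses, and the general case is left open in \cite{FHY}. We prove it in Theorem \ref{th:bmo}.

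Section 2 collects the local theory. In Section 3 we show that the level sets of $f$ are isoparametric in every space form. The proof examines the isotropic tangents of the complexified profile curve, an idea familiar from the study of algebraically integrable billiards \cite{BM,G}. Section 4 contains a unique continuation theorem, the compact case and the classification. Section 5 deals with biharmonic hypersurfaces.

\vspace{0.2cm}
\noindent{\bf Convention.} Hypersurfaces are $C^\infty$ immersions of connected oriented manifolds, $m\ge2$, $n=m-1$, and $N^{m+1}(c)$ is the simply connected space form of curvature $c\in\{-1,0,1\}$.

\section{Preliminaries}

We realize $N^k(c)$ in $\R^{k+1}$ as the component of $x_0^2+c(x_1^2+\dots+x_k^2)=1$ through $(1,0,\dots,0)$. A unit speed curve $\gamma(t)$ in $N^2(c)$, with curvature $\kappa$, has a frame $(\gamma,T,\nu)$ of determinant one satisfying
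\begin{equation}\label{eq:frenet}
\gamma'=T,\qquad T'=\kappa\nu-c\gamma,\qquad \nu'=-\kappa T.
\end{equation}
We denote the dual frame by $(\gamma^*,T^*,\nu^*)$. For $q\in\C^3$ write $q=\alpha_q\gamma+x_qT+y_q\nu$, so that
\begin{equation}\label{eq:q}
\alpha_q'=cx_q,\qquad x_q'=\kappa y_q-\alpha_q,\qquad y_q'=-\kappa x_q.
\end{equation}
The quadratic forms
$$
B(q)=\alpha_q^2+c(x_q^2+y_q^2),\qquad Q(\ell)=c\,\ell(\gamma)^2+\ell(T)^2+\ell(\nu)^2
$$
on $\C^3$ and its dual do not depend on $t$. We use the same letters for the associated bilinear forms. One has
\begin{equation}\label{eq:gram}
Q(\xi)Q(\zeta)-Q(\xi,\zeta)^2=B(\xi\times\zeta).
\end{equation}
A non-zero linear form $\ell$ is also regarded as a line in $\C P^2$, called \textit{isotropic} if $Q(\ell)=0$. At most two isotropic lines pass through a real point.

\begin{lemma}\label{lem:y}
If $\gamma$ is analytic and $\kappa$ is not constant, then $y_q$ is not constant, and $x_q\not\equiv0$, for every $q\ne0$.
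\end{lemma}

\begin{proof}
Otherwise \eqref{eq:q} shows that $x_q=0$, that $y_q$ and $\alpha_q$ are constant, and that $\alpha_q=\kappa y_q$. Hence $q=0$.
\end{proof}

Let $\psi:\Sigma^n\to N^{m+1}(c)$ be a submanifold with a parallel orthonormal normal frame $\eta_1,\eta_2$. For $p\in\Sigma$ and $x\in\R^3$ put
$$
L_p(x)=x_0\psi(p)+x_1\eta_1(p)+x_2\eta_2(p).
$$
The two shape operators commute. Let $E_i$ be their common eigenspaces, with dimensions $n_i$ and eigenvalues $a_i,b_i$. The \textit{focal forms} $\ell_i(x)=x_0-a_ix_1-b_ix_2$ define distinct lines, and
$$
X(L(x))=\ell_i(x)\,d\psi(X),\qquad X\in E_i.
$$
The submanifold is \textit{isoparametric} if the $\ell_i$ and $n_i$ do not depend on $p$. In that case we set $\Omega=\{x\in N^2(c)\ |\ \ell_i(x)>0\text{ for all }i\}$ and $V=\prod\ell_i^{n_i}$.

We need the following standard facts. For $c=-1$ they follow from the decomposition theorem of \cite{Wu}.

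\begin{theorem}[\cite{T85,T87,PT,Wu,Mu}]\label{th:iso}
Let $\Sigma$ be a connected isoparametric submanifold of codimension two in $N^{m+1}(c)$. If $c\ge0$, it is locally an open part of a complete one. If $\Sigma$ is complete, it covers a closed embedded analytic submanifold with globally flat normal bundle, which has the following properties.
\begin{itemize}
\item[(i)] If the line $\ell_i$ meets $N^2(c)$, then the leaves of $E_i$ are round spheres, totally geodesic in the submanifold, and they are the fibres of a fibration. The reflection in $\ell_i$ permutes the lines $\ell_j$ and preserves their multiplicities.
\item[(ii)] If $c=0$, the submanifold is an affine subspace or a product $\R^{n-d}\times\Sigma_0^d$, where $\Sigma_0$ is an isoparametric hypersurface of a round sphere in $\R^{d+2}$. If $\Sigma_0$ has $g$ distinct principal curvatures, then $g\in\{1,2,3,4,6\}$ and their multiplicities $m_1,m_2$ alternate. In polar coordinates, $\Omega$ is the sector $0<\sigma<\pi/g$ and, up to a constant factor,
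$$
V=r^d\sin^{m_1}(g\sigma/2)\cos^{m_2}(g\sigma/2).
$$
\end{itemize}
\end{theorem}

Whether or not $\Sigma$ is isoparametric, the map
\begin{equation}\label{eq:Phi}
\Phi(p,t)=L_p(\gamma(t))
\end{equation}
is an immersion wherever all $\ell_i(\gamma)\ne0$. Its unit normal is $L_p(\nu)$, and its principal curvatures are $\kappa$ and $-\ell_i(\nu)/\ell_i(\gamma)$. Thus $\kappa=-f/2$ if and only if
\begin{equation}\label{eq:ode}
3\kappa=\sum_i n_i\frac{\ell_i(\nu)}{\ell_i(\gamma)}.
\end{equation}
This is the equation of the unparametrized geodesics of $V^{2/3}g_{N^2(c)}$, found in the equivariant case in \cite{MORS}. Its solutions are analytic.

For a biconservative hypersurface, let $W=\{\grad f\neq0\}$ and let $e=\grad f/|\grad f|$ on $W$. The next result is known, but we shall use its proof again.

\begin{proposition}[\cite{HV,TU,BSV}]\label{prop:local}
The integral curves of $e$ are geodesics, and $|\grad f|$ is locally constant on the level sets of $f$ in $W$. Let $\Sigma$ be a small piece of such a level set and $F(p,t)=\exp_p(te)$. Then $\eta_1=d\varphi(e)$, $\eta_2=\eta$ is a parallel normal frame of $\Sigma$, and $\varphi\circ F=\Phi$ for small $t$. Here $\gamma$ has non-constant curvature, starts with the standard frame, and solves \eqref{eq:ode} for the focal forms of every $p\in\Sigma$.
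\end{proposition}

\begin{proof}
Put $\kappa=-f/2$. A multiple principal curvature of locally constant multiplicity is constant along its eigendistribution. As $e(\kappa)\neq0$, the eigenvalue $\kappa$ is simple on a dense subset of $W$. For $X\perp e$, the Codazzi equation gives $\langle(\kappa I-A)\nabla_ee,X\rangle=X(\kappa)=0$. Hence $\nabla_ee=0$ and $X|\grad f|=0$. The frame is parallel because $\langle AX,e\rangle=0$.

By the Gauss lemma, $f\circ F$ depends only on $t$. Along each geodesic $F(p,\cdot)$, the triple $(\varphi,d\varphi(e),\eta)$ therefore solves \eqref{eq:frenet} with the same function $\kappa(t)$. This gives \eqref{eq:Phi}, and then \eqref{eq:ode}.
\end{proof}

We end the section with the behaviour of \eqref{eq:ode} at one of the lines.

\begin{lemma}\label{lem:wall}
Let $x_*\in N^2(c)$ lie on $\ell_1$ and on no other line $\ell_i$. There is a unique germ of analytic curve through $x_*$ which is orthogonal to $\ell_1$ and solves \eqref{eq:ode}. Every solution tending to $x_*$ in finite time is one half of this germ. If the reflection in $\ell_1$ preserves the lines and their multiplicities, it preserves the germ.
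\end{lemma}

\begin{proof}
Rescale so that $Q(\ell_1)=1$, and put $b=\ell_1(\gamma)$, $a=\ell_1(\nu)$, $\beta=n_1/3$. Then $cb^2+b'^2+a^2=1$ and $\kappa=\beta a/b+R$, where $R$ is an analytic function of the frame for $\gamma$ near $x_*$. Let $x$ be the Fermi coordinate along $\ell_1$, vanishing at $x_*$. Near $a=b=0$, for a fixed sign of $b'$, the equation reads
\begin{equation}\label{eq:wall}
\frac{dx}{db}=aH(a,b),\qquad \frac{d(b^\beta a)}{db}=-b^\beta R(x,a,b),
\end{equation}
with $H$ analytic. Its solutions with $(x,a)\to0$ as $b\to0$ are the solutions of
$$
x(b)=b\int_0^1(aH)|_{\theta b}\,d\theta,\qquad a(b)=-b\int_0^1\theta^\beta R|_{\theta b}\,d\theta.
$$
The right-hand sides define a contraction on small holomorphic functions on a small disc. They also define a contraction on small continuous complex functions on a short segment starting at $0$. So there is exactly one such solution, and it is holomorphic. Uniqueness gives the symmetry.

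Now let a solution with $b>0$ tend to $x_*$ in finite time. At a critical point of $b$ close to the end, $b''=\beta a^2/b+O(1)>0$. Since $b\to0$, such a strict minimum would be followed by a local maximum, which is impossible. Hence $b$ is a parameter near the end. The second equation in \eqref{eq:wall} holds along the curve, with $a$ and $R$ bounded. It gives $a=O(b)$, and the uniqueness applies.
\end{proof}

\section{The level sets of the mean curvature function}

Our first result is due to \cite{BSV} when $c=0$. The proof below covers all three geometries.

\begin{theorem}\label{th:levels}
Let $M^m$ be a biconservative hypersurface in $N^{m+1}(c)$. Then the connected components of the level sets of $f$ in $W$ are isoparametric submanifolds of $N^{m+1}(c)$.
\end{theorem}

We shall reduce it to a statement about plane curves. Suppose that a solution $\gamma$ of \eqref{eq:ode}, with non-constant curvature, lies on an irreducible algebraic curve $C\subset\C P^2$. Then $\deg C\geq2$. We denote the normalization of $C$ by $X$ and call its points \textit{places}. The frame, $\kappa$ and $dt$ are meromorphic on a connected finite branched cover $\hat X$ of $X$, and \eqref{eq:ode} holds on all of $\hat X$. Near a place, let $\xi$ be a non-vanishing holomorphic covector representing the tangent line. Then $\nu^*=\pm\xi/\sqrt{Q(\xi)}$.

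The next lemma uses the fact that the coefficient $3$ in \eqref{eq:ode} is odd.

\begin{lemma}\label{lem:parity}
The function $Q(\xi)$ has no simple zero on a smooth branch of $C$. In particular, $C$ is not a conic.
\end{lemma}

\begin{proof}
Let $P(u)\in\C^3$ be a regular parametrization of the branch. Put $\xi=P\times P_u$, $\rho^2=B(P)$ and $\delta=\det(P,P_u,P_{uu})$. From $\gamma=P/\rho$ we get $\nu^*=\xi/(\rho^2t_u)$ and
$$
\kappa\,dt=\frac{\delta\rho}{Q(\xi)}\,du,\qquad
\frac{\ell(\nu)}{\ell(\gamma)}\,dt=\frac{Q(\ell,\xi)}{\rho\,\ell(P)}\,du.
$$
Assume that $Q(\xi)=0$ and $a=Q(\xi,\xi_u)\neq0$ at $u=0$. Since $\xi\times\xi_u=\delta P$, \eqref{eq:gram} gives $\delta^2\rho^2=-a^2$ there. So $\kappa\,dt$ has residue $R=\delta\rho/(2a)\neq0$.

The second form has residue $0$ if $\ell(P(0))\ne0$. For a transversal line $\ell=\xi_u(0)+\lambda\xi(0)$ its residue is $-a/(\delta\rho)=2R$. For the tangent line $\ell=\xi(0)$ it is $2a/(\delta\rho)=-4R$. Thus \eqref{eq:ode} makes $3R$ an even multiple of $R$, a contradiction.

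If $C$ were a conic, the components of $\xi$ would form a basis of the binary quadratics. The binary quartic $Q(\xi)$ has no simple zero, so it would be a square $\xi(q)^2$. Then $y_q=\pm1$, contrary to Lemma \ref{lem:y}.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $\gamma$ have non-constant curvature. Let $\ell_0(s),\dots,\ell_r(s)$ be pairwise distinct real forms, equal to $1$ at $\gamma(0)$ and depending smoothly on $s$ in an interval. Assume that $\gamma$ solves \eqref{eq:ode} for every $s$, with fixed positive integers $n_i$, and that
\begin{equation}\label{eq:codazzi}
\partial_s\ell_i\in\R(\ell_0-\ell_i),\qquad i\ge1.
\end{equation}
Then all the $\ell_i$ are constant.
\end{proposition}

\begin{proof}
Assume that some $\ell_i$ is not constant. We shall repeatedly pass to subintervals of $s$.

\smallskip
\textit{Step 1. The curve $\gamma$ is algebraic.} Fix $s_0$. The rational $1$-forms
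$$
\omega_s=\sum n_i\,d\log\frac{\ell_i(s)}{\ell_i(s_0)}
$$
on $\C P^2$ annihilate the normal direction along $\gamma$. If $\gamma$ is Zariski dense, then $\omega_s\wedge\omega_{s'}=0$ identically, so the non-zero $\omega_s$ all define the same singular foliation. Their polar lines are invariant, and hence there are infinitely many invariant lines. Two invariant lines meet at a singular point, and the singular points are finite in number. So infinitely many invariant lines pass through one point $q$, and the foliation is the pencil through $q$. Then $x_q\equiv0$, contrary to Lemma \ref{lem:y}.

Thus $\gamma$ lies on a curve $C$ as above. Choose a finite set $S\subset C$ outside which $C$ is smooth, $t$ is a local coordinate and the frame is locally holomorphic. At $P\in C\setminus S$ the left-hand side of \eqref{eq:ode} is regular. A tangent line would contribute the only pole of order at least two on the right. So no $\ell_i(s)$ is tangent to $C$ at $P$, and the residue gives
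\begin{equation}\label{eq:res}
\sum_{i:\ P\in\ell_i(s)}n_i\frac{\ell_i(\nu)}{\ell_i(T)}=0\quad\text{at }P.
\end{equation}

\smallskip
\textit{Step 2. The line $\ell_0$ is constant.} Suppose that $\partial_s\ell_0\neq0$. Let $P(s)\in\ell_0(s)\cap(C\setminus S)$ move with non-zero velocity. If $P(s)\in\ell_i(s)$ on an interval, with $i\geq1$, then differentiation and \eqref{eq:codazzi} show that $\ell_i(s)$ is tangent to $C$ at $P(s)$. This has been excluded. So, on a subinterval, $P(s)$ lies only on $\ell_0(s)$, and by \eqref{eq:res} the line $\ell_0(s)$ is the normal line $T^*$ at $P(s)$.

If the lines $\ell_0(s)$ passed through a fixed point $q$ on some interval, there would be such a point $P(s)$, because $C$ is not a line. We would get $x_q\equiv0$. Hence the lines are not concurrent on any interval. On a subinterval they avoid $S$, all their intersection points with $C$ move, and they are normal to $C$ at \emph{all} these points.

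The normals of $C$ form an irreducible curve $\Lambda$ in the dual plane, and $\deg\Lambda\ge2$ by Lemma \ref{lem:y}. Each component of the incidence curve $\{(P,\ell)\in C\times\Lambda\ |\ P\in\ell\}$ maps onto $\Lambda$. It therefore has infinitely many points in common with the graph of the normal map, and so coincides with it. Thus the only member of $\Lambda$ through a generic $P\in C$ is the normal at $P$. The line dual to $P$ meets $\Lambda$ in this single smooth point, so it is tangent to $\Lambda$ there. This means that $(T^*)'(\gamma)=0$, whereas $(T^*)'(\gamma)=-1$ by \eqref{eq:q}.

\smallskip
\textit{Step 3. A relation among the centres.} By \eqref{eq:codazzi}, each non-constant $\ell_i$ now turns about a fixed real point of $\ell_0$, its \textit{centre}. On a subinterval, each line is either constant or moves with non-zero velocity. We may also assume that a moving line is tangent to no branch of $C$ at its centre, and that, apart from its centre, it avoids $S$ and the points of $C$ on the constant lines.

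A \textit{vertex} is a point of $C\setminus\ell_0$ on a moving line. Vertices exist, they are transversal intersections, and they move with non-zero velocity. We may assume that the incidences between lines and vertices do not depend on $s$.

The lines through a given vertex have distinct centres, which form a set $\mathcal F$. For the line with centre $q$ we have $\ell(\nu)/\ell(T)=-x_q/y_q$ at the vertex. As the vertex moves, \eqref{eq:res} gives identities on $\hat X$:
\begin{equation}\label{eq:foci}
\sum_{q\in\mathcal F}w_q\frac{x_q}{y_q}=0,\qquad\text{hence}\qquad\sum_{q\in\mathcal F}w_q\frac{dy_q}{y_q}=0.
\end{equation}
Here the $w_q$ are positive rationals with sum $1$. By Lemma \ref{lem:y}, $|\mathcal F|\ge2$.

The set $\mathcal F$ and the weights are the same for all vertices. Indeed, consider the map which sends a place to the intersection of its tangent line with $\ell_0$. It is not constant, by Lemma \ref{lem:y}. The difference of two of the $1$-forms in \eqref{eq:foci} is the pull-back under this map of the logarithmic form on $\ell_0$ with residues $w_q-w_q'$. So these residues vanish.

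Finally, \eqref{eq:foci} gives, at every place,
\begin{equation}\label{eq:ord}
\ord Q(\xi)=2\sum_{q\in\mathcal F}w_q\ord\xi(q).
\end{equation}

\smallskip
\textit{Step 4. The case $|\mathcal F|\geq3$.} For $q\in\mathcal F$ let $z_q$ be a non-constant affine function on $\C P^2\setminus\ell_0$ whose level lines pass through $q$. Let $d_q$ be its degree on $X$. Any two of the $z_q$ form a system of affine coordinates.

Let $D_s$ be the divisor of the vertices. For each $q\in\mathcal F$ it is a sum of fibres of $z_q$. Hence a non-zero difference $D_s-D_{s'}$ is the divisor of a non-constant function $\pi$ which is a rational function of each $z_q$.

At a given place, choose a coordinate $u$ in which $\pi$, followed by a M\"obius transformation, is a power of $u$. If $z_q$ has local degree $e_q$, then it is a function of $u^{e_q}$. Since $(z_q,z_{q'})$ is generically injective, $e_q$ and $e_{q'}$ are coprime for $q\neq q'$. On the other hand, the $dz_q$ are pairwise independent in a two-dimensional space, so all but at most one of them have the same, minimal, order. The corresponding local degrees are equal, and so they equal $1$. It follows that every branch of $C$ is smooth and that none is tangent to $\ell_0$. Also, $z_q$ can ramify only at a place whose tangent passes through $q$. We call such a place \textit{$q$-special}.

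At least one $q$-special place exists, since $\xi(q)$ has a zero on the dual curve. At such a place \eqref{eq:ord} reads
\begin{equation}\label{eq:ord2}
\ord Q(\xi)=2w_q\ord\xi(q)>0.
\end{equation}
So the tangent, which is the level line of $z_q$ corresponding to that place, is isotropic. Thus $z_q$ takes at most two values at the $q$-special places. If $d_q\geq2$, the Riemann--Hurwitz formula shows that there are exactly two $q$-special places, both totally ramified. In every case $e_q=d_q$ at a $q$-special place.

Now let $w_q<1/2$ and consider a $q$-special place. If it were not on $\ell_0$, we would have $\xi(u)-\xi(0)=O(u^{d_q-1})$ for a suitable $\xi$, and $\ord\xi(q)=d_q-1$. This contradicts \eqref{eq:ord2}. So the place lies over $q$. In suitable coordinates $q=(1:0:0)$ and the branch is $(1:u:h(u))$, with $\ord h=d_q+1$. Then $\xi=(uh'-h,-h',1)$, and \eqref{eq:ord2} gives
$$
d_q\le\ord Q(\xi)=2w_q(d_q+1)<d_q+1.
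$$
Hence $\ord Q(\xi)=d_q$ and $2w_q=d_q/(d_q+1)$. By Lemma \ref{lem:parity}, $d_q\geq2$. Therefore $w_q\geq1/3$, and two branches of $C$ pass through $q$.

At least two of the weights are smaller than $1/2$. They add up to at least $2/3$, so all the weights are smaller than $1/2$. Thus $|\mathcal F|=3$, and $w_q=1/3$, $d_q=2$ for all $q$. But $z_q$ has a pole on each of the four branches through the other two centres, a contradiction.

\smallskip
\textit{Step 5. The case $\mathcal F=\{q,\tilde q\}$.} Write $w,\tilde w$ for the weights and $y,\tilde y$ for $y_q,y_{\tilde q}$. If $w=\tilde w$, then $\xi(q)\xi(\tilde q)$ is a constant multiple of $Q(\xi)$. This is a non-trivial quadratic equation for the dual curve, because $Q$ is not a multiple of a product of two independent real forms. So $C$ is a conic, contrary to Lemma \ref{lem:parity}.

We may therefore assume that $p=\tilde w/w<1$. By \eqref{eq:foci},
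$$
G:=\frac{w}{y}\,q+\frac{\tilde w}{\tilde y}\,\tilde q=\mu\gamma+\nu
$$
for some function $\mu$, and $B(G)=\mu^2+c$. The $T$-component of $G'$ gives
$$
\mu=\kappa(1+\chi),\qquad\chi=w(x_q/y)^2+\tilde w(x_{\tilde q}/\tilde y)^2.
$$
As $\chi\ge0$ on the real curve, $\mu\not\equiv0$. Since $\ell_0(G)=0$, also $\ell_0(\nu)=-\mu\ell_0(\gamma)\not\equiv0$. The equations $\ell_0(G')=0$ and \eqref{eq:ode} become
\begin{equation}\label{eq:chi}
\chi\,d\log\ell_0(\nu)=-d\log\mu
\end{equation}
and
\begin{equation}\label{eq:R}
\frac3{1+\chi}=\sum n_iR(\ell_i),\qquad R(\ell)=\frac{\ell(\nu)}{\ell(G)-\ell(\nu)}.
\end{equation}

We take limits at a pole of $\tilde y$ on $\hat X$. Put $\varepsilon=1/|\tilde y|$, so that $|y|\asymp\varepsilon^p$. We claim that the left-hand side of \eqref{eq:R} has a non-negative limit and that each $R(\ell)$ has a non-positive limit. Since $R(\ell_0)=-1$, this will finish the proof. We use $\ell(\nu)=Q(\ell,\nu^*)$ and $Q(\nu^*)=1$.

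(a) \textit{Let $B(q)\neq0$.} By \eqref{eq:gram}, there are isotropic forms $J,K$ vanishing at $q$ with $Q(J,K)=1$. Choose $\omega$ orthogonal to both, with $\omega(q)=1$. Write $\nu^*=aJ+bK+y\omega$. Then $2ab\to1$. As $\tilde y\to\infty$, after exchanging $J$ and $K$ we may assume that $J(\tilde q)\neq0$ and $\tilde y\sim aJ(\tilde q)$. For $\ell=\alpha J+\beta K+\delta\omega$,
$$
\ell(\nu)=\alpha b+\beta a+\delta Q(\omega)y,\qquad \ell(G)=w\delta/y+\tilde w\ell(\tilde q)/\tilde y.
$$
Thus $R(\ell)$ tends to $-1$ if $\beta\neq0$, to $0$ if $\beta=0\neq\delta$, and to $1/(2\tilde w-1)<0$ if $\beta=\delta=0$. For $\ell_0$ we have $\beta\neq0$, since $\ell_0$ vanishes at $q$ and $\tilde q$. So $|\ell_0(\nu)|\asymp\varepsilon^{-1}$, while $|\mu|\asymp\varepsilon^{-p}$. By \eqref{eq:chi}, $\chi\to-p>-1$.

If $B(q)=0$, then $Q$ has rank one on the forms vanishing at $q$. Choose a basis $J,K$ of these forms with $Q(J)=Q(J,K)=0$ and $Q(K)=1$. Choose $\omega$ with $\omega(q)=1$ and $Q(\omega,K)=0$. Expand $\nu^*$ and $\ell$ as before. Again $\ell(G)=w\delta/y+O(\varepsilon)$, and now $B(G)=O(\varepsilon^{1-p})$, so $\mu^2\to-c$.

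(b) \textit{Let $B(q)=0$ and $c\neq0$.} We can arrange that $Q(J,\omega)=1$ and $Q(\omega)=0$. Then
$$
2ay+b^2=1,\qquad\ell(\nu)=\alpha y+\beta b+\delta a.
$$
If $b$ were bounded, we would get $\tilde y=O(\varepsilon^{-p})$, which is false. So $b\to\infty$ and $a\sim-b^2/(2y)$. Hence $\ell(G)=o(\ell(\nu))$ and $R(\ell)\to-1$ for every $\ell$. The function $\ell_0(\nu)$ has a zero or a pole and $\mu$ has neither, so $\chi\to0$.

(c) \textit{Let $B(q)=0$ and $c=0$.} Now $J$ spans the kernel of $Q$, so $b^2\to1$ and $\ell(\nu)=\beta b+\delta Q(\omega)y$. Thus $R(\ell)\to-1$ if $\delta=0\neq\beta$, and $R(\ell)\to0$ otherwise. The function $\ell_0(\nu)$ is a non-zero multiple of $b$, while $\mu\to0$. By \eqref{eq:chi}, $\chi\to\infty$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:levels}]
Take $\Sigma$ and $\gamma$ as in Proposition \ref{prop:local}. On an open dense subset of $\Sigma$ the $n_i$ are locally constant and the $E_i$, $\ell_i$ are smooth. Let $X\in E_j$ and $Y\in E_i$ be unit vector fields, with $i\neq j$. The Codazzi equations for $\eta_1$ and $\eta_2$ give
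$$
X(\ell_i)=\langle\nabla_YX,Y\rangle(\ell_j-\ell_i).
$$
So Proposition \ref{prop:rigid} applies along the integral curves of $X$, with $\ell_j$ in the role of $\ell_0$. As $j$ is arbitrary, all the focal forms are locally constant on the dense subset. The polynomial $\prod\ell_i^{n_i}=\det(x_0I-x_1A_{\eta_1}-x_2A_{\eta_2})$ depends smoothly on $p\in\Sigma$, and hence it is constant.
\end{proof}

\section{Uniqueness of complete biconservative hypersurfaces}

Let $\varphi:M^m\to N^{m+1}(c)$ be a non-$CMC$ biconservative hypersurface. Let $\Sigma$ be a connected component of a level set of $f$ which meets $W$. The subset of $\Sigma$ on which $|\grad f|$ takes a given positive value is closed, and it is open by Proposition \ref{prop:local}. So $\Sigma$ is contained in $W$. It is an embedded hypersurface of $M$ and a closed subset, and it is isoparametric in $N^{m+1}(c)$.

Let $\gamma:I\to\Omega$ be the maximal solution of \eqref{eq:ode} which starts with the standard frame. At a finite end of $I$ it tends to a point of $\partial\Omega$. We first show that the local description persists across the critical points of $f$.

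\begin{lemma}\label{lem:cont}
Assume that $F(p,t)=\exp_p(te)$ is defined on $\Sigma'\times I'$, where $\Sigma'\subset\Sigma$ is open and $I'\ni0$ is an open interval. Then $\varphi\circ F=\Phi$ and $f\circ F=-2\kappa$ on $\Sigma'\times(I\cap I')$. If an end $t_*$ of $I$ belongs to $I'$, then $\gamma(t_*)$ lies on exactly one line $\ell_i$, and $F(p,t_*)$ is a focal point of $\Sigma$.
\end{lemma}

\begin{proof}
The identities hold near $\Sigma'\times\{0\}$. We continue them for $t>0$, the case $t<0$ being the same. By the proof of Proposition \ref{prop:local} and uniqueness for \eqref{eq:ode}, they persist as long as $\partial_tF=\pm e$ except at isolated values of $t$.

A geodesic tangent to $e$ remains so while it stays in $W$, and then $|\grad f|=2|\kappa'|$ along it. So it cannot leave $W$ before the next zero of $\kappa'$. These zeros are isolated in $I$, and it suffices to cross one of them, say $t_1$, near each $p$.

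The map $F$ is a local diffeomorphism at $(p,t_1)$, because $\gamma(t_1)\in\Omega$. We use it as a chart. The function $f+2\kappa(t)$ vanishes for $t\leq t_1$, so it vanishes to infinite order on $t=t_1$, whereas $\kappa'$ has a zero of finite order. Therefore $-\grad f/(2\kappa'(t))$ extends smoothly across $t=t_1$, and it equals $\partial_t$ for $t\le t_1$. Let $Y$ be its normalization near $(p,t_1)$. For $t\neq t_1$ we have $Y=\pm e$, so the integral curves of $Y$ are geodesics. Hence $Y=\partial_t$ for $t>t_1$ as well.

Finally, let $t_*\in I'$ be an end of $I$. Along $F(p,\cdot)$ the frame converges as $t\to t_*$, and the principal curvatures $-\ell_i(\nu)/\ell_i(\gamma)$ stay bounded. So a focal form which vanishes on $\gamma(t_*)$ also vanishes on $\nu(t_*)$. Only one line has this property. By continuity, $dF$ vanishes on the corresponding $E_i$ at $(p,t_*)$.
\end{proof}

The next theorem needs no completeness. It proves Conjecture 1 of \cite{NO1} in every dimension and every space form.

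\begin{theorem}\label{th:ucp}
Let $M^m$ be a biconservative hypersurface in $N^{m+1}(c)$. If $\grad f$ vanishes to infinite order at one point, then $M$ is $CMC$. In particular, $W$ is either empty or dense.
\end{theorem}

\begin{proof}
Let $x\in\overline W$, and choose $\Sigma$ through a point of $W$ in a small normal ball centred at $x$. Since $\Sigma$ is closed, there is a shortest geodesic from $\Sigma$ to $x$. It has the form $F(p,t)$, with $x=F(p,t_1)$, and it has no focal point before $x$. By Lemma \ref{lem:cont}, $t_1\in\overline I$ and $f=-2\kappa(t)$ along this geodesic.

The function $\kappa$ is non-constant and analytic at $t_1$. When $t_1$ is an end of $I$, this follows from Lemmas \ref{lem:cont} and \ref{lem:wall}. So $\grad f$ does not vanish to infinite order at $x$. The closed set on which it does vanish to infinite order is therefore the open set $M\setminus\overline W$, and $M$ is connected.
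\end{proof}

\begin{theorem}\label{th:compact}
A biconservative hypersurface in $N^{m+1}(c)$ whose shape operator is definite at one point is $CMC$. In particular, a compact biconservative hypersurface in $\R^{m+1}$, in $\mathbb H^{m+1}$ or in an open hemisphere is $CMC$. If it is also embedded, it is a round sphere.
\end{theorem}

\begin{proof}
If $M$ is not $CMC$, then $W$ is dense, so $-\frac12\trace A$ is an eigenvalue of $A$ at every point. This is impossible where $A$ is definite. In the compact case, $A$ is definite at a point farthest from a fixed point of the ambient space, which we take to be the centre in the case of a hemisphere. The last assertion is Alexandrov's theorem.
\end{proof}

We now construct the complete examples. Let $\Sigma$ be a closed embedded connected isoparametric submanifold of codimension two. We call a maximal solution $\gamma:I\to\Omega$ of \eqref{eq:ode} \textit{admissible} if its curvature is not constant and its limit at each finite end of $I$ lies on only one line $\ell_i$. Let $M(\Sigma,\gamma)$ be obtained from $\Sigma\times\overline I$ by collapsing, at each finite end, every leaf of the corresponding $E_i$ to a point. The map \eqref{eq:Phi} descends to $M(\Sigma,\gamma)$. Our main result is the following.

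\begin{theorem}\label{th:main}
For every admissible $\gamma$, the map $\Phi:M(\Sigma,\gamma)\to N^{m+1}(c)$ is a complete, analytic, non-$CMC$ biconservative hypersurface.

Conversely, let $\varphi:M^m\to N^{m+1}(c)$ be a complete non-$CMC$ biconservative hypersurface. Then there are such a pair $(\Sigma,\gamma)$ and an isometry between the universal covers of $M$ and $M(\Sigma,\gamma)$ which identifies the lifts of $\varphi$ and $\Phi$. In particular, $\varphi$ and $\Phi$ have the same image.
\end{theorem}

\begin{proof}
On $\Sigma\times I$ the map $\Phi$ is an analytic immersion with $f=-2\kappa(t)$ and $A\partial_t=\kappa\partial_t$. So it is biconservative and non-$CMC$.

Consider a finite end, on the line $\ell_1$, and let $v_1$ be the unit normal vector of this line. By Theorem \ref{th:iso} and Lemma \ref{lem:wall}, near the end $\gamma=\zeta(b^2)+bv_1$, where $\zeta$ is analytic with values in $\ker\ell_1$. Along a leaf $z$ of $E_1$, the restriction of $L_p$ to $\ker\ell_1$ is a constant map $L_z$, and $L_p(v_1)$ runs over the unit sphere of an $(n_1+1)$-dimensional subspace. These subspaces form a vector bundle over the space of leaves. Near the end, $M(\Sigma,\gamma)$ is a disc bundle in it, and
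$$
\Phi(z,v)=L_z\left(\zeta(|v|^2)\right)+v.
$$
This is an analytic immersion near $v=0$, since $\ell_i(\zeta(0))\neq0$ for $i\neq1$.

The induced metric is $dt^2+\sum\ell_i(\gamma)^2g_\Sigma|_{E_i}$. Along a curve of finite length, $t$ converges in $\overline I$. The tail of the curve then projects to a curve of finite length in $\Sigma$ or, if the limit is an end, in the space of leaves. Both spaces are complete, so the curve converges. Hence $M(\Sigma,\gamma)$ is complete.

Conversely, let $M$ be complete. Take a level component $\Sigma'$ and the curve $\gamma$ as at the beginning of the section. Then $\Sigma'$ is complete, so it covers a closed embedded isoparametric submanifold $\Sigma$, to which its parallel frame descends. The map $F$ is defined on $\Sigma'\times\R$, so $\gamma$ is admissible by Lemma \ref{lem:cont}. Every point of $M$ is reached by a shortest geodesic from $\Sigma'$, and no geodesic minimizes beyond a focal point. Thus $M=F(\Sigma'\times\overline I)$.

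We claim that $\varphi$ maps a neighbourhood of each point $x=F(p,t)$ onto an analytic hypersurface. For $t\in I$ this follows from Lemma \ref{lem:cont}. Let $t$ be an end, on the line $\ell_1$. Then $F(\cdot,t)$ equals $x$ on the whole leaf of $E_1$ through $p$, and this leaf covers a leaf in $\Sigma$. Let $U$ be a neighbourhood of $x$ which is embedded by $\varphi$. The set $F^{-1}(U)\cap(\Sigma'\times\overline I)$ projects onto a neighbourhood of the corresponding point of $M(\Sigma,\gamma)$. So $\varphi(U)$ contains the image under $\Phi$ of that neighbourhood. The two hypersurfaces have the same dimension, and the claim follows.

Therefore $M$ has an analytic structure for which $\varphi$ and the metric are analytic. The two hypersurfaces agree on open subsets. An isometry between connected open subsets of complete simply connected analytic Riemannian manifolds extends to a global isometry \cite[Ch.~VI, Corollary 6.4]{KN}. By analyticity, this extension identifies the lifted immersions.
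\end{proof}

In the Euclidean space all the admissible curves can be listed. Let $\{\Sigma_\sigma\}$, $0\le\sigma\le\pi/g$, be an isoparametric family in the unit sphere $\mathbb S^{d+1}$, where $\sigma$ is the distance to one focal submanifold. Let $\Omega$ and $V$ be as in Theorem \ref{th:iso}(ii). Choose $\sigma_0\in[0,\pi/g]$ if $g\geq2$, and $\sigma_0=\pi/2$ if $g=1$. Let $\gamma_{\sigma_0}=(r(t),\sigma(t))$ be the maximal solution of \eqref{eq:ode} tangent to the unit circle at $(1,\sigma_0)$. For $\sigma_0\in\{0,\pi/g\}$ this means the solution issuing from that point, given by Lemma \ref{lem:wall}.

\begin{theorem}\label{th:euclid}
Up to similarities and coverings, the complete non-$CMC$ biconservative hypersurfaces in $\R^{m+1}$ are exactly
$$
\R^{m-1-d}\times\bigcup_{t\in\overline I} r(t)\,\Sigma_{\sigma(t)}\ \subset\ \R^{m-1-d}\times\R^{d+2},\qquad1\le d\le m-1,
$$
where $\{\Sigma_\sigma\}$ is an isoparametric family in $\mathbb S^{d+1}$ and $(r,\sigma)=\gamma_{\sigma_0}$.
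\end{theorem}

\begin{proof}
An affine subspace $\Sigma$ gives $\kappa=0$, so we need only consider the products in Theorem \ref{th:iso}(ii). Place the origin at the vertex of $\Omega$ and put $U=V^{1/3}$. Equation \eqref{eq:ode} is equivalent to $(UT)'=\grad U$. Since $U$ is homogeneous of degree $d/3$, we obtain, as in \cite{MORS},
\begin{equation}\label{eq:J}
J'=\left(1+\frac d3\right)U>0,\qquad J=U\langle\gamma,T\rangle.
\end{equation}

For $\gamma_{\sigma_0}$ we have $J=0$ at the point of tangency $t=0$. It has no other finite end, because $J\to0$ at a finite end. It is unbounded: otherwise $J$ would be bounded, while $U\ge|J|/r$ would be bounded below for $|t|\geq1$, contrary to \eqref{eq:J}. At $t=0$, equation \eqref{eq:ode} gives $3|\kappa|=d$ at an interior point, and $(3+n_1)|\kappa|=d-n_1>0$ at a point of a line $\ell_1$. So $\gamma_{\sigma_0}$ is neither a line nor a circle, and it is admissible.

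Conversely, let $\gamma$ be admissible and $g\geq2$. If $J$ has a zero, then $\gamma$ is tangent to a circle centred at the origin. The same is true at a finite end, by Lemma \ref{lem:wall}. In both cases $\gamma$ is homothetic to some $\gamma_{\sigma_0}$.

Otherwise $I=\R$, and we may assume that $J>0$. Then $\gamma$ is bounded for $t\le0$, and $\int_{-\infty}^0U\,dt<\infty$ by \eqref{eq:J}. For $v\in\Omega$, the function $U\langle T,v\rangle$ has derivative $\partial_vU>0$ and tends to $0$ along a sequence $t\to-\infty$. So it is positive. Thus two independent linear coordinates of $\gamma$ are monotone and bounded for $t\leq0$. This half of $\gamma$ then has finite length, which is absurd.

For $g=1$ we have $U=y^{d/3}$ in the half-plane $y>0$, and $y^{d/3}x'$ is a constant $a$. Since $\gamma$ is not a line, $a\neq0$. So $y$ has a positive lower bound, $I=\R$, and $y''=\frac d3a^2y^{-1-2d/3}$. It follows that $y$ attains its minimum. A translation along the axis and a homothety take $\gamma$ to $\gamma_{\pi/2}$.
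\end{proof}

\begin{remark}
For $m=2$ we must have $d=g=1$. The profile curve is $x=\frac32\left(u+\frac12\sinh2u\right)$, $y=\cosh^3u$, and we recover the surfaces $\tilde S_{\tilde C_0}$ of \cite{NO1}. For homogeneous isoparametric families, the curves $\gamma_{\sigma_0}$ and their asymptotics were studied in \cite{MORS}. The list above also contains the inhomogeneous families, and the theorem says that it is exhaustive.
\end{remark}

\section{Biharmonic hypersurfaces in $\mathbb S^{m+1}$}

\begin{theorem}\label{th:bmo}
Every biharmonic hypersurface in $\mathbb S^{m+1}$ is $CMC$.
\end{theorem}

\begin{proof}
Assume that $W\neq\emptyset$, and take $\Sigma$ and $\gamma$ as in Proposition \ref{prop:local}. By Theorems \ref{th:levels} and \ref{th:iso}, the $\ell_i$ are the mirrors of a finite reflection group of $\mathbb S^2$ which preserves the multiplicities. Rescale them so that $Q(\ell_i)=1$, and put $\tau_i=\ell_i(T)/\ell_i(\gamma)$ and $h_i=\ell_i(\nu)/\ell_i(\gamma)$. Then
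\begin{equation}\label{eq:sys}
3\kappa=\sum n_ih_i,\qquad h_i'=-\tau_i(\kappa+h_i),\qquad\tau_i'=\kappa h_i-1-\tau_i^2,
\end{equation}
and \eqref{eq:bih} becomes
\begin{equation}\label{eq:bih2}
\kappa''+\kappa'\sum n_i\tau_i=\kappa\left(\kappa^2+\sum n_ih_i^2-m\right).
\end{equation}
Eliminating derivatives with \eqref{eq:sys}, as in \cite{FHY}, we find that \eqref{eq:bih2} is equivalent to $\Psi=0$, where
\begin{align*}
\Psi={}&\sum n_i\tau_i^2(\kappa+h_i)-\frac13\left(\sum n_i\tau_i\right)\sum n_i\tau_i(\kappa+h_i)\\
&-3\kappa^3-2\kappa\sum n_ih_i^2+(2n+3)\kappa.
\end{align*}
If $(\tau_i,h_i)=(\tau,h)$ for lines of total multiplicity $\mu$, and $(\tau_i,h_i)=0$ for the others, then the cubic part of $\Psi$ equals
\begin{equation}\label{eq:cubic}
\frac\mu9\,h\left((9-\mu^2)\tau^2-(\mu^2+6\mu)h^2\right).
\end{equation}
For $\tau^2=-h^2$ this is $-\mu(1+2\mu/3)h^3$.

\smallskip
\textit{Case 1: $\gamma$ is algebraic.} Consider a pole of $\nu$ on $\hat X$, of order $l$.

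Suppose first that $\gamma$ is finite there. Then $T=\nu\times\gamma$ also has a pole of order $l$. Its leading coefficient $T_0$ is a null vector orthogonal to $\gamma$, and the leading coefficient of $\nu$ is $\pm\sqrt{-1}\,T_0$. Since $d\gamma=T\,dt$, the forms $dt$, $T\,dt$ and $\nu\,dt$ are holomorphic. For lines not passing through the point, $\tau_i\,dt$ and $h_i\,dt$ are therefore holomorphic. But $d\nu=-\kappa T\,dt$ shows that $\kappa\,dt$ has a pole, so some lines pass through the point. They are real, hence not isotropic, and so they do not vanish on $T_0$. For these lines the forms $\tau_i\,dt=d\log\ell_i(\gamma)$ have the same non-zero residue, and $h_i\sim\pm\sqrt{-1}\,\tau_i$ with a common sign. By \eqref{eq:cubic}, $\Psi$ has a pole, which is impossible.

So $\gamma$ has a pole, of order $k$, and its leading coefficient $\gamma_\infty$ is a null vector. As $d\nu=-\kappa\,d\gamma$, we have $\ord\kappa=k-l$. Let $\ell$ be any real unit form with $\ell(\gamma_\infty)\neq0$, and let $\tau,h$ be its associated functions. Then
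$$
h/\kappa\to-k/l,\qquad1+\tau^2+h^2=\ell(\gamma)^{-2}\to0.
$$
At most one real line contains the non-real point $\gamma_\infty$. By \eqref{eq:sys} such a line $\ell_*$ occurs among the $\ell_i$, and $\kappa/h_*$ tends to a real number $\theta>0$.

Put $j=\ord\ell_*(\gamma)>-k$, so that $\ord\ell_*(\nu)=j+k-l$. From $d\log\ell_*(\nu)=-(\kappa/h_*)\,d\log\ell_*(\gamma)$ we get $l-k=(1+\theta)j$. Moreover,
$$
\frac{\tau_*}{\tau}\to-\frac jk,\qquad\frac{h_*}{h}\to-\frac{l}{k\theta},\qquad1+\tau_*^2+h_*^2=\ell_*(\gamma)^{-2}.
$$
If $l>k$, then $0<j<l-k$, so $\tau^2\sim-h^2$ and $\tau_*^2\sim-h_*^2$. This gives $\theta j=l$, although $\theta j<l-k$. If $l<k$, then $j<0$ and $h,h_*\to0$, so $\tau^2,\tau_*^2\to-1$. This gives $j=-k$, which is also false.

Hence $l=k$ and $j=0$, and $\ell_*(\nu)$ is finite. Now $\kappa\to\kappa_0\neq0$, $h\to-\kappa_0$, $\tau$ is bounded and $\tau_*\to0$. The identity
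$$
1+\tau\tau_*+hh_*=\frac{Q(\ell,\ell_*)}{\ell(\gamma)\ell_*(\gamma)}
$$
gives $h_*\to1/\kappa_0$. Then \eqref{eq:sys} gives $(n-n_*+3)\kappa_0^2=n_*$. Thus $\tau^2\to-1-\kappa_0^2\neq0$. Since $\tau\,dt$ has a pole, so does $dt$, and therefore $\kappa',\kappa''\to0$. In the limit, \eqref{eq:bih2} becomes
$$
(\kappa_0^2-1)\left((n-n_*+1)\kappa_0^2-n_*\right)=0.
$$
The second factor equals $-2\kappa_0^2$. So $\kappa_0^2=1$ and $2n_*=n+3$.

At most one line has multiplicity greater than $n/2$, so $\ell_*$ is the same at all the poles of $\nu$. Such poles exist, as $\nu$ is not constant. The function $\ell_*(\nu)$ has no pole on the compact surface $\hat X$, and so it is constant. This contradicts Lemma \ref{lem:y}.

\smallskip
\textit{Case 2: $\gamma$ is not algebraic.} Equations \eqref{eq:frenet} and \eqref{eq:ode} define a rational vector field $D$ on $SO(3,\C)$. Let $Z$ be the Zariski closure of the curve $(\gamma,T,\nu)$. It is irreducible, $D$ is tangent to it, and $\Psi=0$ on it.

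Let $\ell_1$ be any of the lines, and put $b=\ell_1(\gamma)$, $v=\ell_1(T)$, $a=\ell_1(\nu)$, so that $a^2+b^2+v^2=1$. Near a point which lies only on $\ell_1$, the vectors $T$ and $\nu$ are linear in $(v,a)$, with coefficients holomorphic in $\gamma$. By \eqref{eq:cubic},
\begin{equation}\label{eq:lead}
b^3\Psi=\frac{n_1}9\,a\left(9-n_1^2-(9+6n_1)a^2\right)+O\left(|b|(1+|a|)^3\right).
\end{equation}
In particular, $\Psi\not\equiv0$ on $SO(3,\C)$. As $Z$ dominates the complex sphere, $\dim Z=2$. So $Z$ is birational to a normal finite branched cover of the complex sphere.

Above all but finitely many points of $\{b=0\}$, this cover has local coordinates $(x,u)$, where $x$ is the Fermi coordinate and $b=u^k$ for some $k\ge1$, and the frame can have poles only along $u=0$. By \eqref{eq:lead}, $a$ has no pole there, so the frame is holomorphic. We have
$$
D=(Dx)\,\partial_x+\frac{v}{ku^{k-1}}\,\partial_u,
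$$
with $Dx$ holomorphic. So $b\,Dv$ vanishes on $u=0$. On the other hand, $b\,Dv=b(\kappa a-b)$ equals $n_1a^2/3$ there. Thus $a=0$ and $v=\pm1$ on $u=0$.

The holomorphic field $u^{k-1}D$ is therefore transversal to $u=0$, and its integral curves through $u=0$ solve \eqref{eq:wall} with $a\to0$. By the uniqueness established in the proof of Lemma \ref{lem:wall}, we conclude: \textit{for all but finitely many points of the great circle $\ell_1$, the solution orthogonal to $\ell_1$ at that point lies in $Z$, and so satisfies \eqref{eq:bih2}.}

Let such a solution cross $\ell_1$ at $t=0$. By symmetry, $\kappa$ is even. Also $\tau_1=1/t+O(t)$, so \eqref{eq:sys} gives $h_1=-\kappa$ and $h_1''=-\kappa''/3$ at $t=0$. Hence, at $t=0$, \eqref{eq:sys} and \eqref{eq:bih2} give
\begin{align}
(3+n_1)\kappa&=\sum_{i\neq1}n_ih_i,\notag\\
\left(3+\frac{n_1}3\right)\kappa''&=\sum_{i\ne1}n_i(2\tau_i^2+1-\kappa h_i)(\kappa+h_i),\label{eq:w1}\\
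(1+n_1)\kappa''&=\kappa\Big((1+n_1)\kappa^2+\sum_{i\neq1}n_ih_i^2-m\Big).\label{eq:w2}
\end{align}
These equations do not depend on the orientation of the curve. We finish according to the rank of the reflection group.

In rank one there is a single line, and the orthogonal solutions are great circles. So $\kappa$ vanishes on infinitely many curves in $Z$, and hence on $Z$. This is false.

In rank two all the lines pass through one point. Cross $\ell_1$ at distance $\theta$ from it, with $\nu$ pointing away from it. Then $h_i=\cot\theta$ for $i\neq1$, and $\kappa$ is a positive multiple of $\cot\theta$. For $\theta$ slightly smaller than $\pi/2$, \eqref{eq:w1} gives $\kappa''>0$, while \eqref{eq:w2} gives $\kappa''<0$.

In rank three a chamber is a spherical triangle. Its angles are submultiples of $\pi$ with sum greater than $\pi$, so one of them is $\pi/2$. Exactly two lines $\ell_1,\ell_2$ pass through that vertex. Cross $\ell_1$ at distance $\theta\to0$ from it. Then $h_2=\cot\theta$, $\tau_2=0$, the functions $\tau_i,h_i$ with $i\ne1,2$ are bounded, and $\kappa\sim n_2/((3+n_1)\theta)$. Now \eqref{eq:w1} gives $\kappa''\to-\infty$, while \eqref{eq:w2} gives $\kappa''\to+\infty$.

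Every case is impossible, so $W$ is empty.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKY} \c{S}. Andronic, A. Kayhan, R. Ye\u{g}in \c{S}en, \textit{Pinching rigidity results for compact biconservative hypersurfaces}, arXiv:2611.37663.

\bibitem{BMO} A. Balmu\c{s}, S. Montaldo, C. Oniciuc, \textit{Classification results for biharmonic submanifolds in spheres}, Israel J. Math. 168 (2008).

\bibitem{BM} M. Bialy, A.E. Mironov, \textit{Angular billiard and algebraic Birkhoff conjecture}, Adv. Math. 313 (2017).

\bibitem{BSV} H. Bibi, M. Soret, M. Ville, \textit{Biconservative hypersurfaces in Euclidean spaces}, arXiv:2610.16434.

\bibitem{CMOP} R. Caddeo, S. Montaldo, C. Oniciuc, P. Piu, \textit{Surfaces in three-dimensional space forms with divergence-free stress-bienergy tensor}, Ann. Mat. Pura Appl. 193 (2014).

\bibitem{FO} D. Fetcu, C. Oniciuc, \textit{Biharmonic and biconservative hypersurfaces in space forms}, arXiv:2012.12476.

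\bibitem{FHY} Y. Fu, M.-C. Hong, D. Yang, \textit{Biharmonic hypersurfaces in space forms}, arXiv:2610.04165.

\bibitem{G} A. Glutsyuk, \textit{On polynomially integrable Birkhoff billiards on surfaces of constant curvature}, J. Eur. Math. Soc. 23 (2021).

\bibitem{HV} Th. Hasanis, Th. Vlachos, \textit{Hypersurfaces in $E^4$ with harmonic mean curvature vector field}, Math. Nachr. 172 (1995).

\bibitem{K} A. Kayhan, \textit{Compact biconservative hypersurfaces in space forms: rigidity without scalar curvature assumptions}, arXiv:2506.05875.

\bibitem{KN} S. Kobayashi, K. Nomizu, \textit{Foundations of Differential Geometry}, Vol. I, Interscience, 1963.

\bibitem{MORS} S. Montaldo, C. Oniciuc, A. Ratto, A. Siffert, \textit{Cohomogeneity one biconservative hypersurfaces in Euclidean spaces and spheres}, arXiv:2611.41089.

\bibitem{MP} S. Montaldo, A. P\'ampano, \textit{On the existence of closed biconservative surfaces in space forms}, arXiv:2009.03233.

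\bibitem{Mu} H.F. M\"unzner, \textit{Isoparametrische Hyperfl\"achen in Sph\"aren}, I and II, Math. Ann. 251 (1980) and 256 (1981).

\bibitem{NO1} S. Nistor, C. Oniciuc, \textit{On the uniqueness of complete biconservative surfaces in $\R^3$}, arXiv:1711.07253.

\bibitem{NO2} S. Nistor, C. Oniciuc, \textit{On the uniqueness of complete biconservative surfaces in $3$-dimensional space forms}, arXiv:1910.04131.

\bibitem{PT} R.S. Palais, C.-L. Terng, \textit{Critical Point Theory and Submanifold Geometry}, Lecture Notes in Math. 1353, Springer, 1988.

\bibitem{T85} C.-L. Terng, \textit{Isoparametric submanifolds and their Coxeter groups}, J. Differential Geom. 21 (1985).

\bibitem{T87} C.-L. Terng, \textit{Submanifolds with flat normal bundle}, Math. Ann. 277 (1987).

\bibitem{TU} N.C. Turgay, A. Upadhyay, \textit{On biconservative hypersurfaces in $4$-dimensional Riemannian space forms}, arXiv:1702.05469.

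\bibitem{Wang} Z. Wang, \textit{Minimality and nonlinear spectral rigidity of hypersurfaces in real space forms}, arXiv:2610.00214.

\bibitem{Wu} B. Wu, \textit{Isoparametric submanifolds of hyperbolic spaces}, Trans. Amer. Math. Soc. 331 (1992).

\end{thebibliography}

\end{document}
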